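# Cylindrical singularities and the Ball–Murat conjecture on lower semicontinuity

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The question treated here originates in the existence theory of nonlinear elasticity, where the stored energy may grow much faster than the power that provides coerciveness (see [3]). The model functional is

$$I(u)=\int_\Omega f(Du)\,dx,\qquad u\in W^{1,p}(\Omega;\mathbb R^m),\tag{1.1}$$

with $\Omega\subset\mathbb R^n$ bounded and open and $f\ge0$. One asks for which $f$ this functional is sequentially weakly lower semicontinuous.

For $p=\infty$ and real-valued continuous $f$ the answer is Morrey's quasiconvexity [16]. The same answer holds for finite $p$ if $f(F)\le C(1+|F|^p)$ (Meyers [15], Acerbi and Fusco [1], Marcellini [14]). To dispense with this bound, Ball and Murat [4] called $f$ *$W^{1,p}$-quasiconvex* if

$$\int_\Omega f(F+D\varphi)\,dx\ge|\Omega|\,f(F)\tag{1.2}$$

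for all matrices $F$, all bounded open $\Omega$ and all $\varphi\in W^{1,p}_0(\Omega;\mathbb R^m)$. They proved that this condition is necessary for lower semicontinuity, and that it is not sufficient for certain discontinuous integrands taking the value $+\infty$. They conjectured that it is sufficient whenever $f$ is continuous ([4], Section 3).

Later work has approached the conjecture from several sides. Fonseca and Malý [8] proved lower semicontinuity along sequences in $W^{1,q}$ for quasiconvex integrands of growth $q<np/(n-1)$. Without growth conditions, Pedregal [17] showed that it suffices to require Jensen's inequality for all homogeneous $W^{1,p}$ gradient Young measures. Kristensen [12] showed that this stronger condition characterizes semicontinuity when the gradients may be perturbed by fields tending to zero in $L^p$. The classical failures of semicontinuity for $|\det F|$ [4, 13] occur for $p<n$, where (1.2) fails too, and so they do not decide the question. To our knowledge the conjecture has remained open.

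We prove that it is false. For every $1\le p<\infty$, $n\ge4$ and $m\ge5$ we construct a real-valued continuous integrand with

$$|F|^p\le f(F)\le C(1+|F|^q)\tag{1.3}$$

for some finite $q$, which is $W^{1,p}$-quasiconvex although $I$ is not weakly lower semicontinuous (Theorem 5.1). By Morrey's theorem the range of $p$ cannot be enlarged. In particular $p>n$ is allowed, so the phenomenon is unrelated to cavitation. The dimensions $n=2,3$ are not covered.

The use of cylinders is suggested by the work of Ansini and Braides [2] on oscillating boundaries. Their energies are coercive only on a set which, at each height, is modelled on a cylinder. They first determine the actual domain of the limit by means of an auxiliary degenerate energy. This is done by slicing, by comparison with exactly cylindrical problems, and by using the control that survives along the generators. Only afterwards do they treat the non-convex energy, by density arguments on that domain. We use no theorem of [2], but our argument has a similar outline. Their cylinders are built on the superlevel sets of the profile, while ours are the superlevel sets of $|Du|$.

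Accordingly, the paper has two parts. We first study the auxiliary energy

$$J(u)=\int|Du|^{q-2}\operatorname{dist}^2(Du,K)\,dx,\tag{1.4}$$

where $K$ is a cone of matrices with vanishing last column. We show that compactly supported maps of finite energy belong to $W^{1,q}$, whereas periodic ones need not. The reason is that singular lines of finite energy exist, but can neither bend nor end. In the second part we turn this difference of domains into the counterexample.

The cone $K$ and the null Lagrangian adapted to it are due to Šverák and Yan [19], who used them to construct non-Lipschitz minimizers. Their algebraic inequality is verified below for completeness. The use of such an inequality to obtain compactness and regularity goes back to Šverák [18]. Theorem 4.6 is in the spirit of the rigidity estimate of Friesecke, James and Müller [9], and the level-set argument in Theorem 4.9 is that of Caffarelli and Peral [6]. For quasiconvex envelopes of distance functions see Zhang [20], and for the link between $L^q$ estimates and quasiconvexity see Iwaniec [11].

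## 2. Notation and Preliminaries

Unless otherwise stated, $n=4$ and $m=5$. We write $x=(x',x_4)$ with $x'\in\mathbb R^3$. A *cube* of centre $x$ and radius $r$ is a set $Q=Q(x,r)=x+(-r,r)^4$, and $tQ=Q(x,tr)$. We put $Y=(0,1)^4$ and

$$\|V\|_A=\Bigl(\frac1{|A|}\int_A|V|^2dx\Bigr)^{1/2}.$$

If $Q'\subset Q$ have radii $r'$ and $r$, then $\|V\|_{Q'}\le(r/r')^2\|V\|_Q$. The letters $c,C$ denote positive constants that may change from line to line. *Quasiconvex* means $W^{1,\infty}$-quasiconvex.

We use four standard facts.

**(A)** The maximal function $\mathcal Mg(x)=\sup_{Q\ni x}|Q|^{-1}\int_Q|g|$ is lower semicontinuous, and $\mathcal M$ is bounded on $L^t(\mathbb R^4)$ for $t>1$.

**(B)** (Gehring's lemma; [10], Chapter 6.) Let $g\in L^2(\Omega)$ satisfy
$$\|g\|_Q\le C\Bigl(\frac1{|2Q|}\int_{2Q}|g|^{4/3}dx\Bigr)^{3/4}$$
whenever $2Q\subset\Omega$. Then there is $t>2$, depending only on $C$, such that $\|g\|_{L^t(\Omega')}\le C'\|g\|_{L^2(\Omega)}$ for $\Omega'\subset\subset\Omega$, with $C'=C'(C,\Omega',\Omega)$.

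**(C)** ([7], Chapters 5 and 6.) If $g$ is real-valued, continuous and bounded below, then
$$g^{qc}(F)=\inf\Bigl\{\int_Yg(F+D\varphi)\,dx:\varphi\in W_0^{1,\infty}(Y;\mathbb R^5)\Bigr\}$$
is continuous and quasiconvex, and $\inf g\le g^{qc}\le g$.

**(D)** If $f$ is continuous and quasiconvex and $|f(F)|\le C(1+|F|^q)$, then (1.2) holds for every $\varphi\in W^{1,q}(\mathbb R^4;\mathbb R^5)$ vanishing outside $\Omega$. This follows by mollifying $\varphi$ and working in a cube that contains $\overline\Omega$.

## 3. The method of the auxiliary energy

Under standard growth conditions, periodic and compactly supported test functions are interchangeable, thanks to a cut-off argument (see [5]). For a degenerate energy the two classes may have different regularity. We exploit this in five steps.

*Step 1.* Choose a cone $K$ such that all solutions of $Du\in K$ are independent of $x_4$, and the non-affine entire solutions are singular along a line (Propositions 4.1 and 4.5).

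*Step 2.* Compare an arbitrary map, on each cube, with one of these cylindrical solutions (Theorem 4.6).

*Step 3.* Slide a cube along the generators. If $J(u)$ is finite, a large gradient persists until the cube leaves the support of $u$, which is absurd (Proposition 4.7).

*Step 4.* Slice across the generators. By Step 3 an incipient singular line must be interrupted in each slice, and the cost of the interruptions bounds $\int|Du|^q$ (Proposition 4.8 and Theorem 4.9).

*Step 5.* Construct a quasiconvex integrand of growth $q$ that controls $J$ and favours singular lines. Step 4 and (D) give (1.2), while a periodic array of singular lines violates semicontinuity (Section 5).

## 4. Energies degenerating on a cone

Throughout this section we fix

$$0<\alpha\le\tfrac14,\qquad q=2+\frac{64}\alpha.$$

Constants depend only on $\alpha$ unless we say otherwise. The description of the domain of $J$ is given at the end of the section.

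### 4.1. An auxiliary problem. Definition of the cone

We identify $\mathbb R^5$ isometrically with the space of symmetric trace-free $3\times3$ matrices. A matrix $F\in\mathbb M^{5\times4}$ is then an array $(F_{ijk})$ with $i,j\le3$ and $k\le4$, and $(Du)_{ijk}=D_ku_{ij}$. For $\xi\in\mathbb R^3\setminus\{0\}$ let

$$U(\xi)=|\xi|^{-1-\alpha}\Bigl(\xi\otimes\xi-\frac{|\xi|^2}3\,\mathrm{Id}\Bigr),\qquad\Gamma(\xi)=(DU(\xi)\,|\,0).$$

The map $\Gamma$ is positively homogeneous of degree $-\alpha$. We define

$$K=\Gamma(\mathbb R^3\setminus\{0\})\cup\{0\},\qquad d(F)=\operatorname{dist}(F,K).$$

Note that $d(F)\le|F|$.

For $|\nu|=1$ and $k\le3$ we have

$$\Gamma(\nu)_{ijk}=-(1+\alpha)\nu_i\nu_j\nu_k+\delta_{ik}\nu_j+\delta_{jk}\nu_i-\tfrac{1-\alpha}3\,\delta_{ij}\nu_k.\tag{4.1}$$

Hence, with $\kappa=\frac23(4-\alpha)$,

$$\sum_j\Gamma(\nu)_{ijj}=\sum_j\Gamma(\nu)_{jij}=\kappa\nu_i,\qquad\sum_j\Gamma(\nu)_{jji}=0.\tag{4.2}$$

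Let $T(z)=|z|\,\Gamma(z/|z|)$, with $T(0)=0$, and let $(\pi F)_i=\kappa^{-1}\sum_{j\le3}F_{ijj}$. The map $T$ is Lipschitz, positively $1$-homogeneous and smooth away from $0$. Moreover $\pi T(z)=z$ and $K=T(\mathbb R^3)$. It follows that $K$ is a closed cone and

$$|F-T(\pi F)|\le C\,d(F).\tag{4.3}$$

We also have $\Gamma=T\circ\Theta$, where $\Theta(\xi)=|\xi|^{-1-\alpha}\xi$ is a diffeomorphism of $\mathbb R^3\setminus\{0\}$.

Finally, consider the symmetric bilinear form

$$L(F,F')=\sum_{i,j,k\le3}\bigl(F_{ijj}F'_{ikk}-F_{ijk}F'_{ikj}\bigr),\qquad L(F)=L(F,F).$$

Since $L(F)$ is a sum of $2\times2$ minors, $\int L(Dw)\,dx=0$ for all compactly supported $w\in W^{1,2}$.

**Proposition 4.1.**

*(i) For all $F,F'\in\mathbb M^{5\times4}$,*
$$c|F-F'|^2\le L(F-F')+C\bigl(d(F)^2+d(F')^2\bigr).\tag{4.4}$$

*(ii) Let $\xi\ne0$ and $A\in\mathbb M^{3\times3}$. If $D^2U_{ij}(\xi)A$ is symmetric for all $i,j$, then $A$ is a multiple of the identity.*

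*Proof.* (i) Let $\nu,\nu'$ be unit vectors and $t=\nu\cdot\nu'$. By (4.1),
$$\sum\Gamma(\nu)_{ijk}\nu'_i\nu'_j\nu'_k=-(1+\alpha)t^3+\tfrac{5+\alpha}3\,t.$$
Together with (4.2) this gives
$$\begin{aligned}L(\Gamma(\nu),\Gamma(\nu'))&=\kappa^2t-\Bigl[(1+\alpha)^2t^3-\tfrac{(1+\alpha)(5+\alpha)}3\,t+\tfrac{2+\alpha}3\,\kappa t\Bigr]\\&=(7-2\alpha+\alpha^2)\,t-(1+\alpha)^2t^3=:\ell(t).\end{aligned}$$
We have $\ell(1)=6-4\alpha\ge1$, and $\ell'\ge4-8\alpha-2\alpha^2\ge1$ on $[-1,1]$. Therefore, for $z=\rho\nu$ and $z'=\rho'\nu'$ with $\rho,\rho'\ge0$,
$$L(T(z)-T(z'))=\ell(1)(\rho-\rho')^2+2\rho\rho'(\ell(1)-\ell(t))\ge|z-z'|^2\ge c\,|T(z)-T(z')|^2.$$
This proves (4.4) on $K$. The general case follows from (4.3) and Young's inequality.

(ii) Since $U$ is homogeneous and $U(R\xi)=RU(\xi)R^T$ for rotations $R$, we may take $\xi=e_3$. With $S_{ij}=e_i\otimes e_j+e_j\otimes e_i$ we find
$$D^2U_{12}(e_3)=S_{12},\qquad D^2U_{13}(e_3)=-\alpha S_{13},\qquad D^2U_{23}(e_3)=-\alpha S_{23}.$$
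If $\{i,j,k\}=\{1,2,3\}$, the symmetry of $S_{ij}A$ means that $A_{ii}=A_{jj}$ and $A_{ik}=A_{jk}=0$. The three choices of $k$ give the conclusion. ∎

**Proposition 4.2.**

*(i) If $Q$ has radius $r$ and $u,v\in W^{1,2}(2Q;\mathbb R^5)$, then*
$$\|Du-Dv\|_Q\le C\bigl(r^{-1}\|u-v\|_{2Q}+\|d(Du)\|_{2Q}+\|d(Dv)\|_{2Q}\bigr).\tag{4.5}$$

*(ii) For all $F$ and all $\varphi\in W_0^{1,\infty}(Y;\mathbb R^5)$,*
$$\int_Y|D\varphi|^2dx\le C\int_Yd(F+D\varphi)^2dx.\tag{4.6}$$

*Proof.* (i) Let $w=u-v$ and let $\chi$ be a cut-off function between $Q$ and $2Q$ with $|D\chi|\le C/r$. From $\int L(D(\chi w))=0$ we get
$$\int\chi^2L(Dw)\,dx\le C\int_{2Q}\bigl(r^{-1}\chi|Dw||w|+r^{-2}|w|^2\bigr)dx.$$
Apply (4.4) to $Du$ and $Dv$, multiply by $\chi^2$, integrate, and use Young's inequality.

(ii) Apply (4.4) to $F+D\varphi(x)$ and $F+D\varphi(y)$, and integrate over $Y\times Y$. The term containing $L$ vanishes, because $\int L(D\varphi)=0$ and $\int D\varphi=0$. The left-hand side becomes $2c\int|D\varphi|^2$. ∎

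### 4.2. Comparison with cylindrical solutions

**Definition 4.3.** For $a=(\mu,b)\in(\mathbb R\times\mathbb R^3)\setminus\{0\}$ let $V_a(x)=\Gamma(\mu x'+b)$. The set $\mathcal S$ of *cylindrical fields* consists of the fields $V_a$ and the zero field. If $\mu\ne0$, the line $\{x'=-b/\mu\}$ is the *axis* of $V_a$. The remaining elements of $\mathcal S$ are constant and have no axis.

**Remark 4.4.** (i) Each $V\in\mathcal S$ is independent of $x_4$, takes values in $K$, and is the gradient of a map in $W^{1,2}_{\rm loc}$. The set $\mathcal S$ is invariant under translations and dilations of $x$. It is a cone, since $V_{ta}=t^{-\alpha}V_a$ for $t>0$.

(ii) For every cube $Q$, the map $a\mapsto V_a\in L^2(Q)$ is injective and of class $C^1$. Its derivative in the direction $\dot a=(\dot\mu,\dot b)$ is
$$D\Gamma(\mu x'+b)\,[\dot\mu x'+\dot b].\tag{4.7}$$
Indeed, $\Gamma$ is injective. Near $\mu=0$ all the functions involved are smooth on $\overline Q$. For $\mu\ne0$ we use that $\Gamma\in W^{1,2}_{\rm loc}(\mathbb R^3)$, which holds because $2(1+\alpha)<3$.

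(iii) On $Q=Q(0,1)$, homogeneity and (ii) give
$$c|a|^{-\alpha}\le\inf_Q|V_a|\le\|V_a\|_Q\le C|a|^{-\alpha}.$$
Thus $a\mapsto V_a$ is a homeomorphism onto $\mathcal S\setminus\{0\}$, and each bounded sequence in $\mathcal S$ has a subsequence converging in $L^2(Q)$ to an element of $\mathcal S$. By (i), there is $c_0\in(0,1]$ such that
$$\inf_Q|V|\ge c_0\|V\|_Q\quad\text{for all }V\in\mathcal S\text{ and all cubes }Q.\tag{4.8}$$

The next proposition describes the solutions of the inclusion $Du\in K$ and of its linearization.

**Proposition 4.5.** *Let $Q$ be a cube.*

*(i) If $u\in W^{1,2}(Q;\mathbb R^5)$ and $Du\in K$ a.e., then $Du$ coincides on $Q$ with an element of $\mathcal S$.*

*(ii) Let $a=(\mu,b)\neq0$ and $w\in W^{1,2}(Q;\mathbb R^5)$. If $Dw(x)$ belongs to the range of $D\Gamma(\mu x'+b)$ for a.e. $x$, then $Dw$ has the form (4.7) for some $\dot a$.*

*Proof.* In both cases the function is independent of $x_4$. Let $P\subset\mathbb R^3$ be the cross-section of $Q$.

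(i) Apply (4.5) to $u$ and $u(\cdot+h)+\text{const}$, for small $h$. By the Sobolev–Poincaré inequality, $g=Du(\cdot+h)-Du$ satisfies the hypothesis of (B) uniformly in $h$. Also, by (4.5), its local $L^2$ norms are $O(|h|)$. Hence $z=\pi Du$ belongs to $W^{1,t}_{\rm loc}(P)$ for some $t>2$.

On $\{z\ne0\}$ put $\xi=\Theta^{-1}(z)$, so that $Du=\Gamma(\xi)$. The chain rule along lines gives, a.e. on this set,
$$D^2u_{ij}=D^2U_{ij}(\xi)\,D\xi,$$
where derivatives are taken in $x'$. By Proposition 4.1(ii), $D\xi=\mu(x')\,\mathrm{Id}$ there, for some scalar function $\mu$.

For almost every square $\Sigma=P\cap\{x_3=\text{const}\}$, the restriction of $z$ belongs to $W^{1,t}_{\rm loc}(\Sigma)$ and is therefore continuous. Let $O$ be a component of $\Sigma\cap\{z\ne0\}$. On $O$ the map $\xi$ is locally Sobolev, with $D_1\xi=\mu e_1$ and $D_2\xi=\mu e_2$. Cross-differentiation shows that $\mu$ is constant on $O$. So $\xi$ is affine and bounded on $O$, and $|z|=|\xi|^{-\alpha}$ is bounded away from zero there. Consequently $O$ is relatively closed, and $O=\Sigma$.

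The same holds in the other two coordinate directions. The characteristic function of $\{z=0\}$ is thus constant on almost every coordinate square, and hence a.e. constant in $P$. If $z=0$ a.e. we are done. Otherwise the same observation applies first to $\mu$ and then to $\xi-\mu x'$, and gives $\xi=\mu x'+b$.

(ii) Let $\xi_0=\mu x'+b$ and $P_0=P\cap\{\xi_0\ne0\}$, a connected open set. Since $D\Gamma$ is injective, $Dw=D\Gamma(\xi_0)[\eta]$ with $\eta\in L^2_{\rm loc}(P_0;\mathbb R^3)$. In the sense of distributions,
$$D_kD_lw=\mu\sum_iD_kD_lD_iU(\xi_0)\,\eta_i+\sum_iD_lD_iU(\xi_0)\,D_k\eta_i\qquad(k,l\le3).$$
Hence all the matrices $D^2U_{ij}(\xi_0)D\eta$ are symmetric. By Proposition 4.1(ii), the linear map that sends a trace-free $A$ to the skew parts of the matrices $D^2U_{ij}(\xi_0)A$ is injective. It therefore has a left inverse depending smoothly on $x'\in P_0$. It follows that $D\eta=\dot\mu\,\mathrm{Id}$ for a distribution $\dot\mu$, which is constant by cross-differentiation. Thus $\eta=\dot\mu x'+\dot b$. ∎

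For a given map $u$ we define its *excess* on $Q$ by
$$\mathcal E(Q)=\min_{V\in\mathcal S}\|Du-V\|_Q.$$
The minimum exists by Remark 4.4(iii), and a minimizer will be called *optimal on $Q$*. Note that $\mathcal E(Q)\le\|Du\|_Q$.

**Theorem 4.6.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all cubes $Q$ and all $u\in W^{1,2}(2Q;\mathbb R^5)$,*
$$\mathcal E(Q)\le\varepsilon\,\mathcal E(2Q)+C_\varepsilon\|d(Du)\|_{2Q}.\tag{4.9}$$

*Proof.* By scaling we take $Q=Q(0,1)$. Suppose that the statement fails for some $\varepsilon$. Since $K$ and $\mathcal S$ are cones and $\mathcal E(Q)\le4\mathcal E(2Q)$, there are maps $u_j$ whose excesses satisfy
$$\mathcal E_j(2Q)=1,\qquad\mathcal E_j(Q)>\varepsilon,\qquad\|d(Du_j)\|_{2Q}\to0.$$
Let $V^j$ be optimal for $u_j$ on $2Q$. We pass to subsequences without relabelling.

Suppose first that $\|V^j\|_{2Q}$ is bounded. After subtracting constants, $u_j$ converges weakly in $W^{1,2}(2Q)$ and strongly in $L^2(2Q)$ to some $u$. By (4.5), applied to pairs $u_j,u_l$, the gradients converge in $L^2_{\rm loc}(2Q)$. Hence $Du\in K$ a.e., and Proposition 4.5(i) yields $\mathcal E_j(Q)\to0$, a contradiction.

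Otherwise we may write $V^j=t_jV_{a_j}$ with $t_j\to+\infty$, $|a_j|=1$ and $a_j\to a=(\mu,b)$. Let $Dw_j=Du_j-V^j$. We may assume that $Dw_j\rightharpoonup Dw$ in $L^2(2Q)$. Put $z_j=\pi V^j$, so that $|z_j|\ge ct_j$ on $2Q$. By (4.3),
$$Dw_j=T(z_j+\pi Dw_j)-T(z_j)+o(1)\quad\text{in }L^2(2Q).$$
For $z\ne0$ and all $\zeta$ we have
$$|T(z+\zeta)-T(z)-DT(z)[\zeta]|\le C|\zeta|^2/|z|.$$
This follows from Taylor's formula if $|\zeta|\le|z|/2$, and from the Lipschitz bound otherwise. Thus $Dw_j-DT(z_j)[\pi Dw_j]\to0$ in $L^1(2Q)$. Since $DT$ is $0$-homogeneous, $DT(z_j)\to DT(\pi V_a)$ boundedly and a.e. We conclude that
$$Dw=DT(\pi V_a)[\pi Dw].$$
As $\Gamma=T\circ\Theta$, this matrix lies in the range of $D\Gamma(\mu x'+b)$. By Proposition 4.5(ii), $Dw$ is given by (4.7) for some $\dot a$.

Now let $\widetilde V^j=t_jV_{a_j+\dot a/t_j}\in\mathcal S$. By Remark 4.4(ii), $\widetilde V^j-V^j\to Dw$ strongly in $L^2(2Q)$. Hence $Du_j-\widetilde V^j\rightharpoonup0$. Choose potentials $v_j$ of $\widetilde V^j$ such that $u_j-v_j$ has mean zero. Then $u_j-v_j\to0$ in $L^2(2Q)$, and (4.5) gives $\|Du_j-\widetilde V^j\|_Q\to0$. This again contradicts $\mathcal E_j(Q)>\varepsilon$. ∎

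### 4.3. The domain of the auxiliary energy

In this subsection $u$ is a map such that

$$u\in W^{1,2}(\mathbb R^4;\mathbb R^5)\text{ has compact support},\qquad J(u)=\int_{\mathbb R^4}|Du|^{q-2}d(Du)^2dx<+\infty.\tag{4.10}$$

On cubes of radius $r$ centred on its axis, a cylindrical field has size of order $r^{-\alpha}$. We first show that $Du$ cannot be as singular as this.

**Proposition 4.7.** *There is $r_0=r_0(u)>0$ such that $\|Du\|_Q\le3r^{-\alpha/2}$ for all cubes $Q$ of radius $r\le r_0$.*

*Proof.* In this proof the constants, and the required smallness of $r$, may depend on $u$ but not on the centre of the cube. We claim that for small $r$
$$\|Du\|_Q\ge r^{-\alpha/2}\quad\Longrightarrow\quad\mathcal E(Q)\le C_1r^2.\tag{4.11}$$

Set $\tau=r^{-\alpha/8}$, so that $\tau^{q-2}=r^{-8}$ and $\|Du\|_Q\ge\tau^4$. Let $N$ be the largest integer with $2^N\le\tau$, and let $Q'=2^jQ$ with $1\le j\le N$. Then
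$$\|Du\|_{Q'}\ge4^{-j}\|Du\|_Q\ge\tau^2.$$

We split $d(Du)$ according to the size of $|Du|$. On the set where it is large,
$$\|d(Du)\chi_{\{|Du|>\tau\}}\|_{Q'}^2\le r^{-4}\tau^{2-q}J(u)=r^4J(u).\tag{4.12}$$
On the complement $d(Du)\le\tau$, and
$$\|\chi_{\{|Du|\le\tau\}}\|_{Q'}\le\frac4{c_0}\,\frac{\mathcal E(Q')}{\|Du\|_{Q'}}.\tag{4.13}$$
Inequality (4.13) is trivial if $\mathcal E(Q')\ge\frac12\|Du\|_{Q'}$. Otherwise, by (4.8), an optimal field $V$ satisfies $|V|\ge\frac{c_0}2\|Du\|_{Q'}$ on $Q'$. For small $r$ we have $\tau\le\frac{c_0}4\tau^2\le\frac{c_0}4\|Du\|_{Q'}$. So $|Du-V|\ge\frac{c_0}4\|Du\|_{Q'}$ wherever $|Du|\le\tau$, and (4.13) is Chebyshev's inequality.

From (4.12) and (4.13) we obtain
$$\|d(Du)\|_{Q'}\le Cr^2+C\tau^{-1}\mathcal E(Q').$$
Apply Theorem 4.6 with $2\varepsilon=2^{-32/\alpha}$. For small $r$,
$$\mathcal E(2^{j-1}Q)\le2^{-32/\alpha}\,\mathcal E(2^jQ)+Cr^2\qquad(1\le j\le N).$$
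Since $2^{-32N/\alpha}\le(\tau/2)^{-32/\alpha}=Cr^4$ and $\mathcal E(2^NQ)\le\|Du\|_{2^NQ}\le Cr^{-2}$, iteration proves (4.11).

We now slide the cube along the generators. Suppose that $\|Du\|_Q>3r^{-\alpha/2}$, and let $Q_i=Q+ire_4$ and $R_i=Q_i\cap Q_{i+1}$. The set $R_i$ is one half of each of these two cubes. A cylindrical field has the same norm on $R_i$, $Q_i$ and $Q_{i+1}$. Hence
$$\bigl|\,\|Du\|_{Q_l}-\|Du\|_{R_i}\bigr|\le3\,\mathcal E(Q_l)\qquad(l=i,i+1).\tag{4.14}$$
If $\|Du\|_{Q_i}\ge2r^{-\alpha/2}$, then (4.11) and (4.14) give, for small $r$,
$$\|Du\|_{Q_{i+1}}\ge2^{-1/2}\|Du\|_{R_i}\ge2^{-1/2}(2r^{-\alpha/2}-3C_1r^2)\ge r^{-\alpha/2}.$$
So (4.11) applies to $Q_{i+1}$ too, and (4.14) improves this bound to
$$\|Du\|_{Q_{i+1}}\ge\|Du\|_{Q_i}-6C_1r^2.$$

Let $\Delta$ be the diameter of the support of $u$. In $\Delta/r+3$ steps the total loss is $O(r)$. By induction, if $r$ is small, $\|Du\|_{Q_i}\ge2r^{-\alpha/2}$ for all $i\le\Delta/r+3$. But $Q_0$ meets the support of $u$, so one of these cubes does not. This is a contradiction. ∎

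Put
$$s=\frac4\alpha,\qquad h=\bigl(\mathcal M(d(Du)^2)\bigr)^{1/2},\qquad H=\bigl(\mathcal M(h^s)\bigr)^{1/s}.$$
Since $q>s>2$ and $d(F)\le|F|$, fact (A) gives
$$\int H^qdx\le C\int d(Du)^qdx\le C\,J(u).\tag{4.15}$$

**Proposition 4.8.** *For every cube $Q$ there is $V^Q\in\mathcal S$ such that*
$$\sup_Q|V^Q|\le C\|V^Q\|_Q,\qquad\|Du-V^Q\|_Q\le C\inf_QH,$$
*with $C$ independent of $u$ and $Q$.*

*Proof.* Iterating (4.9) with $\varepsilon=\frac12$, and using $\mathcal E(2^jQ)\le\|Du\|_{2^jQ}\to0$, we get
$$\mathcal E(Q)\le C\inf_Qh\quad\text{for every cube }Q.\tag{4.16}$$

We fix $\delta\in(0,\frac14)$ with the following property. Let $Q=Q(x,r)$, let $V\in\mathcal S$ have an axis through $x$, and let $V'\in\mathcal S$ satisfy $\|V'-V\|_Q\le2\delta\|V\|_Q$. Then $V'$ has an axis, this axis contains a point $y\in\frac12Q$ with $y_4=x_4$, and
$$\|V'\|_{Q(y,r/2)}\ge2^{7\alpha/8}\|V'\|_Q.\tag{4.17}$$
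To see that such a $\delta$ exists, reduce by scaling to $Q=Q(0,1)$ and $V=V_{(\pm1,0)}$. For $V'=V$ the ratio of the two norms in (4.17) is $2^\alpha$, and we conclude by Remark 4.4(iii).

Call a cube $Q$ *axial* if $\|Du-V\|_Q\le\delta\|V\|_Q$ for some $V\in\mathcal S$ with an axis through the centre of $Q$. We claim that every axial cube $Q=Q(x,r)$ satisfies
$$\int_{x'+(-r,r)^3}h(y',x_4)^s\,dy'\ge c\,r^3\|Du\|_Q^s.\tag{4.18}$$

Fix $\delta'>0$ so small that
$$4\delta'\le\delta(1-\delta'),\qquad2^{7\alpha/8}(1-\delta')-4\delta'\ge2^{3\alpha/4}.$$
Suppose that $Q$ is axial and that $\mathcal E(Q)\le\delta'\|Du\|_Q$, and let $V'$ be optimal on $Q$. Since $\|Du\|_Q\le2\|V\|_Q$, we have $\|V'-V\|_Q\le2\delta\|V\|_Q$. For the cube $Q'=Q(y,r/2)\subset Q$ in (4.17),
$$\|Du-V'\|_{Q'}\le4\delta'\|Du\|_Q,\qquad\|V'\|_{Q'}\ge2^{7\alpha/8}(1-\delta')\|Du\|_Q.$$
Thus $Q'$ is axial and $\|Du\|_{Q'}\ge2^{3\alpha/4}\|Du\|_Q$.

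An axial cube has $\|Du\|_Q>0$, and $3\alpha/4>\alpha/2$. By Proposition 4.7, this step cannot be repeated indefinitely. Starting from any axial cube $Q$, we therefore reach a cube $Q^*\subset Q$ of radius $2^{-j}r$, for some $j\ge0$, whose centre has last coordinate $x_4$ and which satisfies
$$\mathcal E(Q^*)>\delta'\|Du\|_{Q^*}\ge\delta'\,2^{3\alpha j/4}\|Du\|_Q.$$
By (4.16) and the choice of $s$, we have $h^s\ge c\,2^{3j}\|Du\|_Q^s$ at every point of $Q^*$. The central slice of $Q^*$ has three-dimensional measure $8\cdot2^{-3j}r^3$, and (4.18) follows.

Now let $Q$ be any cube, of radius $r$, and let $V$ be optimal on $4Q$. By (4.16),
$$\mathcal E(4Q)\le C\Bigl(\frac1{|4Q|}\int_{4Q}h^sdx\Bigr)^{1/s}\le C\inf_QH.\tag{4.19}$$
If $V$ is constant, or its axis does not meet $2Q$, then $\sup_Q|V|\le C\inf_Q|V|$. In this case we take $V^Q=V$ and use (4.19).

If the axis meets $2Q$, we take $V^Q=0$. It suffices to show that
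$$\|Du\|_{4Q}\le C\inf_QH.\tag{4.20}$$
This follows from (4.19) if $\mathcal E(4Q)>\frac{c_0\delta}{32}\|Du\|_{4Q}$. In the opposite case, let $y\in2Q$ be any point of the axis. Then $Q(y,r)\subset4Q$ and, by (4.8),
$$\|V\|_{Q(y,r)}\ge\frac{c_0}2\|Du\|_{4Q},\qquad\|Du-V\|_{Q(y,r)}\le16\,\mathcal E(4Q)\le\frac{c_0\delta}2\|Du\|_{4Q}.$$
So $Q(y,r)$ is axial and $\|Du\|_{Q(y,r)}\ge\frac{c_0}4\|Du\|_{4Q}$. Apply (4.18) to these cubes and integrate in $y_4$, over an interval of length $4r$. We obtain
$$\int_{4Q}h^sdx\ge c\,r^4\|Du\|_{4Q}^s,$$
which implies (4.20). ∎

We are ready to describe the compactly supported maps of finite energy.

**Theorem 4.9.** *There is $C_*=C_*(\alpha)$ such that every $u$ satisfying (4.10) belongs to $W^{1,q}(\mathbb R^4;\mathbb R^5)$, and*
$$\int_{\mathbb R^4}|Du|^qdx\le C_*\int_{\mathbb R^4}d(Du)^qdx.\tag{4.21}$$

*Proof.* For $\lambda>0$ let $\mathcal Q_\lambda$ be the family of maximal dyadic cubes with $\|Du\|_Q>\lambda$, and let $O_\lambda$ be their union. Then $\|Du\|_Q\le4\lambda$ for $Q\in\mathcal Q_\lambda$, and $|O_\lambda|\le\lambda^{-2}\int|Du|^2$. Up to a null set, $O_\lambda$ contains $\{|Du|>\lambda\}$.

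Let $0<\varepsilon\le1$, and let $Q\in\mathcal Q_\lambda$ satisfy $\inf_QH\le\varepsilon\lambda$. By Proposition 4.8,
$$\sup_Q|V^Q|\le(A-1)\lambda,\qquad\|Du-V^Q\|_Q\le C\varepsilon\lambda,$$
with $A=A(\alpha)>1$. Every $Q'\in\mathcal Q_{A\lambda}$ contained in $Q$ then has $\|Du-V^Q\|_{Q'}\ge\lambda$. The total measure of these cubes is therefore at most $C\varepsilon^2|Q|$.

The other cubes of $\mathcal Q_\lambda$ lie in $\{H>\varepsilon\lambda\}$. Since each cube of $\mathcal Q_{A\lambda}$ lies in a cube of $\mathcal Q_\lambda$,
$$|O_{A\lambda}|\le C\varepsilon^2|O_\lambda|+|\{H>\varepsilon\lambda\}|.$$
Choose $\varepsilon$ with $CA^q\varepsilon^2\le\frac12$. Multiplying by $A^q\lambda^{q-1}$ and integrating over $(0,R)$, we get
$$\int_0^{AR}\lambda^{q-1}|O_\lambda|\,d\lambda\le\frac12\int_0^R\lambda^{q-1}|O_\lambda|\,d\lambda+C\int H^qdx.$$
The first integral on the right is finite because $q>2$, so it can be absorbed. Letting $R\to+\infty$ and using (4.15), we obtain (4.21) with a finite right-hand side. ∎

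**Example 4.10.** Compact support cannot be replaced by periodicity. Let $\omega=(-\frac12,\frac12)^3$, and let $\chi\in C_c^\infty(\omega)$ equal $1$ near the origin. Put
$$\psi(x)=\chi(x')\,U(x')\qquad(x'\in\omega),$$
and extend $\psi$ periodically. This map is bounded, Hölder continuous and independent of $x_4$. Near the singular lines $D\psi\in K$, and $|D\psi|$ behaves like the distance to them raised to the power $-\alpha$. Away from them $D\psi$ is bounded. Hence
$$\int_Y|D\psi|^{q-2}d(D\psi)^2dx<+\infty,\qquad\int_Y|D\psi|^qdx=+\infty,\tag{4.22}$$
while $\psi\in W^{1,p}_{\rm loc}$ for all $p<3/\alpha$.

## 5. $W^{1,p}$-quasiconvex integrands without lower semicontinuity

We now combine Theorem 4.9 with Example 4.10 to obtain the main result.

**Theorem 5.1.** *Let $n\ge4$, $m\ge5$ and $1\le p<\infty$. There exist $q<\infty$ and a continuous function $f:\mathbb M^{m\times n}\to[0,+\infty)$ satisfying (1.3) with the following properties.*

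*(i) $f$ is $W^{1,1}$-quasiconvex, and in particular $W^{1,p}$-quasiconvex.*

*(ii) For every non-empty bounded open $\Omega\subset\mathbb R^n$ there is a sequence $(u_j)$ converging to $0$ uniformly and weakly in $W^{1,p}(\Omega;\mathbb R^m)$ such that*
$$\lim_{j\to+\infty}\int_\Omega f(Du_j)\,dx<|\Omega|\,f(0).$$

### 5.1. Proof of the result

We may assume that $p\ge4$: if $f$ has the required properties for $p=4$, then $1+f$ has them for all smaller exponents. We first take $n=4$ and $m=5$, and use Section 4 with
$$\alpha=\frac1p,\qquad q=64p+2.$$
We begin by replacing the density of $J$ with a comparable quasiconvex function.

**Proposition 5.2.** *There exist a continuous quasiconvex function $G$ and a constant $C_0$ such that*
$$0\le G(F)\le C|F|^{q-2}d(F)^2\quad\text{for all }F,\qquad G(F)\ge c|F|^{q-2}d(F)^2\quad\text{if }|F|\ge C_0.$$

*Proof.* For $R>0$ let $d_R$ be the distance from $K\cup\{|F|\le R\}$, and let $g_R=(d_R^2)^{qc}$. Then $0\le g_R\le d^2$, and $g_R(F)=0$ for $|F|\le R$. We claim that
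$$g_R(F)\ge c\,d(F)^2\quad\text{if }|F|\ge C_0R,\tag{5.1}$$
with $c$ and $C_0\ge4$ independent of $R$.

If $|X|>2R$ then $d(X)\le2d_R(X)$, and if $|X|\le2R$ then $d(X)\le2R$. Let $\varphi\in W_0^{1,\infty}(Y;\mathbb R^5)$ and $|F|\ge C_0R$. Where $|F+D\varphi|\le2R$ we have $|D\varphi|\ge C_0R/2$. Hence
$$\int_Yd(F+D\varphi)^2dx\le4\int_Yd_R(F+D\varphi)^2dx+\frac{16}{C_0^2}\int_Y|D\varphi|^2dx.$$
By (4.6), the last term can be absorbed if $C_0$ is large. Using (4.6) again,
$$d(F)^2\le2\int_Y\bigl(d(F+D\varphi)^2+|D\varphi|^2\bigr)dx\le C\int_Yd_R(F+D\varphi)^2dx.$$
Taking the infimum over $\varphi$ proves (5.1).

Now set
$$G=\sum_{j\ge0}2^{j(q-2)}g_{2^j}.$$
Only the indices with $2^j<|F|$ contribute to $G(F)$. The sum is thus locally finite, so $G$ is continuous and quasiconvex, and the upper bound holds. For the lower bound, apply (5.1) to the index $j$ with $C_02^j\le|F|<C_02^{j+1}$. ∎

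*Proof of Theorem 5.1.* With $C_*$ as in Theorem 4.9 and $\Lambda>0$, define
$$W_\Lambda(F)=\max\bigl\{C_*d(F)^q-|F|^q,\,-\Lambda\bigr\}$$
and
$$f(F)=|F|^p+G(F)+W_\Lambda^{qc}(F)+\Lambda.\tag{5.2}$$
By (C) and Proposition 5.2, $f$ is continuous and quasiconvex, and
$$|F|^p+G(F)\le f(F)\le C_\Lambda(1+|F|^q).\tag{5.3}$$

We prove (i), for any $\Lambda$. Let $\varphi\in W_0^{1,1}(\Omega;\mathbb R^5)$, extended by zero, and let $F$ be given. We may assume that $\int_\Omega f(F+D\varphi)\,dx$ is finite. Choose $\zeta\in C_c^\infty(\mathbb R^4)$ equal to $1$ near $\overline\Omega$, and put
$$u(x)=\varphi(x)+\zeta(x)Fx.$$
Then $Du=F+D\varphi$ in $\Omega$, and $Du$ is bounded outside $\Omega$. By (5.3) and Proposition 5.2, the map $u$ satisfies (4.10). Theorem 4.9 gives $u\in W^{1,q}$, and hence $\varphi\in W^{1,q}(\mathbb R^4;\mathbb R^5)$. Inequality (1.2) now follows from (D).

We turn to (ii). Compactly supported Lipschitz maps satisfy (4.10). Hence (4.21) yields $W_\Lambda^{qc}(0)\ge0$, and
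$$f(0)\ge\Lambda.$$
Let $\psi$ be the map of Example 4.10. It belongs to $W^{1,p}_{\rm loc}$, since $\alpha p=1<3$. We have
$$\int_Yf(D\psi)\,dx-\Lambda\le\int_Y\bigl(|D\psi|^p+G(D\psi)\bigr)dx+\int_YW_\Lambda(D\psi)\,dx.$$
By (4.22) and Proposition 5.2, the first integral on the right is finite, and it does not depend on $\Lambda$. As $\Lambda\to+\infty$, the function $W_\Lambda(D\psi)$ decreases to $C_*d(D\psi)^q-|D\psi|^q$. It is bounded above by $C_*d(D\psi)^q$, which is integrable. By monotone convergence and (4.22), the last integral tends to $-\infty$. We can therefore fix $\Lambda$ so that
$$\int_Yf(D\psi)\,dx<f(0).\tag{5.4}$$
The maps $u_j(x)=\psi(jx)/j$ tend to $0$ uniformly and are bounded in $W^{1,p}(\Omega;\mathbb R^5)$, so they converge weakly to $0$. Since $f(D\psi)$ is periodic and locally integrable,
$$\int_\Omega f(Du_j)\,dx\to|\Omega|\int_Yf(D\psi)\,dx<|\Omega|\,f(0).$$

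Finally, let $n\ge4$ and $m\ge5$ be arbitrary. In (5.2) we keep the term $|F|^p$, and evaluate $G$ and $W_\Lambda^{qc}$ on the upper left $5\times4$ block of $F$. Let $\varphi$ be a test function of finite energy, extended by zero to a large cube. For a.e. $(x_5,\dots,x_n)$, the argument above shows that the first five components of the corresponding slice of $\varphi$ belong to $W^{1,q}(\mathbb R^4)$. We apply (D) to $G+W_\Lambda^{qc}$ on each slice and integrate, and we use Jensen's inequality for $|F|^p$. This gives (i). The proof of (ii) is unchanged if $\psi$ is completed by zero components and taken independent of the new variables. ∎

### 5.2. Consequences for minimum problems

The same integrand shows that boundary conditions on the two ends of a cylinder can affect the minimal energy per unit volume, however long the cylinder is. Let $p\ge4$, let $f$ be given by (5.2) with $\Lambda$ as in (5.4), and let $\Omega_t=\omega\times(0,t)$ for $t>0$. Put
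$$\gamma=f(0)-\int_Yf(D\psi)\,dx>0.$$

**Proposition 5.3.**

*(i) For every $t>0$, the minimum of $t^{-1}\int_{\Omega_t}f(Du)\,dx$ on $W_0^{1,p}(\Omega_t;\mathbb R^5)$ is $f(0)$. If $u$ is required to vanish only on $\partial\omega\times(0,t)$, the infimum is at most $f(0)-\gamma$.*

*(ii) The function $\overline f(\overline F)=f(\overline F\,|\,0)$ on $\mathbb M^{5\times3}$ is quasiconvex but not $W^{1,p}$-quasiconvex. More precisely,*
$$\inf_{W_0^{1,p}(\omega;\mathbb R^5)}\int_\omega\overline f(Dv)\,dx'\le\min_{W_0^{1,\infty}(\omega;\mathbb R^5)}\int_\omega\overline f(Dv)\,dx'-\gamma.$$

*Proof.* The first assertion of (i) is Theorem 5.1(i). The second follows by testing with $\psi$.

For (ii), let $v\in W_0^{1,\infty}(\omega;\mathbb R^5)$. Apply (1.2) on $\Omega_t$, with $F=(\overline F\,|\,0)$, to $v(x')\min\{1,x_4,t-x_4\}$. The contribution of the two ends is bounded independently of $t$. Dividing by $t$ and letting $t\to+\infty$ shows that $\overline f$ is quasiconvex. The minimum on the right is therefore $f(0)$, and $\psi$ is admissible on the left. ∎

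In particular, at $F=0$ the homogenization formulas for $f$ with periodic and with Dirichlet boundary conditions have different values. Under standard growth conditions they always agree [5].
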